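\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Translates of product measures]{Effective equidistribution of translates of product measures in the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge 2$ and let $\lambda$ be the product of an absolutely friendly measure on $\R^{d-1}$ and an absolutely friendly measure on $\R$. We prove that the expanding translates of $\lambda$ equidistribute in $SL_{d+1}(\R)/SL_{d+1}(\Z)$ with an exponential rate, and that $\lambda$ satisfies the theorems of Khintchine and Groshev. No self-similarity, curvature or Fourier decay is assumed, and the measures on $\R$ may have arbitrarily small dimension. Both conclusions fail for absolutely friendly measures that are not products.
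\end{abstract}

\maketitle

\section{Introduction and results}

Let $G=SL_{d+1}(\R)$ and $\Gamma=SL_{d+1}(\Z)$, and let $X=G/\Gamma$ be the space of unimodular lattices, with Haar probability measure $\mu_G$. For $t\in\R$ and $v\in\R^d$ put
\[
 a_t=\begin{pmatrix} e^{t/(d+1)}I_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad
 u(v)=\begin{pmatrix} I_d&v\\0&1\end{pmatrix}.
\]
The matrices $u(v)$ form the expanding horospherical subgroup of $a_1$. If $\lambda$ is an absolutely continuous probability measure on $\R^d$, then mixing gives
\begin{equation}\label{equid}
 \lim_{t\to\infty}\int_{\R^d} f(a_tu(v)z_0)\,d\lambda(v)=\int_X f\,d\mu_G
\end{equation}
for all $z_0\in X$ and $f\in C_c(X)$.

Shah asked, for general homogeneous spaces, which singular measures $\lambda$ share this property \cite{Gor,Sha10}. The known answers rest on one of three kinds of structure.

The first is curvature. Shah \cite{Sha09} proved \eqref{equid} for analytic curves not contained in a hyperplane. Ubis \cite{Ubi} obtained a rate for curved submanifolds of small codimension in quotients of $SL_2(\R)^d$, and L.~Yang \cite{Yan} did so for curves in $SL_3(\R)/SL_3(\Z)$. The second is a strong average decay of $\widehat\lambda$, which forces the dimension to be large; see \cite{DJ}, and \cite{CYu} for related Diophantine results. The third is self-similarity, which turns \eqref{equid} into a problem about a random walk \cite{SW,KL}. Here the decisive results are due to B\'enard, He and Zhang \cite{BHZ1,BHZ2}, who proved \eqref{equid} with a rate, and Khintchine's theorem, for all irreducible self-similar measures. Products of self-similar measures are treated in \cite{AG,Zha}, and images of them in \cite{Shao}.

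We show that none of these is needed when one coordinate is independent of the others. The only regularity we ask for is the following condition of Kleinbock, Lindenstrauss and Weiss \cite{KLW}.

\begin{definition}[Absolutely friendly measure]\label{friendly}
A compactly supported probability measure $\lambda$ on $\R^k$ is \emph{absolutely friendly} if there are $C,\alpha>0$ such that
\begin{gather*}
 \lambda(B(x,2\rho))\le C\lambda(B(x,\rho)),\\
 \lambda(\{x'\in B(x,\rho):\dist(x',\mathcal L)<\epsilon\rho\})\le C\epsilon^\alpha\lambda(B(x,\rho))
\end{gather*}
for all $x\in\supp\lambda$, $0<\rho\le1$, $\epsilon>0$ and all affine hyperplanes $\mathcal L$.
\end{definition}

Every Ahlfors regular measure of positive dimension on $\R$ is absolutely friendly. So is any product of absolutely friendly measures \cite[Theorem 2.4]{KLW}.

By itself this condition does not imply \eqref{equid}. For $d=1$, consider the natural measure on the set $F_2$ of numbers with partial quotients $1$ and $2$. It is Ahlfors regular, and its translates based at $\Z^2$ stay in a compact set. In any dimension, the usual Cantor construction of badly approximable vectors gives Ahlfors regular counterexamples of dimension larger than $d-1$, and these are absolutely friendly too. See \cite{FSU} for other failures of Khintchine's theorem in this class.

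\begin{definition}[Sobolev norms]
Let $\g$ be the Lie algebra of $G$, acting on $C^\infty(X)$ by differentiation of left translations. We write $\|f\|_{S^l}$ for the sum of the $L^\infty$ norms of the derivatives of $f$ of order at most $l$ in a fixed basis of $\g$. We write $\|f\|_{H^l}$ for the same sum with $L^2(\mu_G)$ norms.
\end{definition}

\begin{theorem}[Main result]\label{main}
Let $d\ge2$, and let $\lambda_1$ and $\lambda_2$ be absolutely friendly measures on $\R^{d-1}$ and $\R$. There are $c>0$ and $l\in\N$ such that for all $z_0\in X$, $t\ge0$ and $f\in C^\infty(X)$ we have
\[
 \int_{\R}\Big|\int_{\R^{d-1}} f(a_tu(x,y)z_0)\,d\lambda_1(x)-\int_Xf\,d\mu_G\Big|\,d\lambda_2(y)\ll_{\lambda_1,\lambda_2,z_0} e^{-ct}\|f\|_{S^l}.
\]
In particular $\lambda=\lambda_1\times\lambda_2$ satisfies \eqref{equid} with an exponential rate.
\end{theorem}

Kleinbock, Lindenstrauss and Weiss \cite[Section 10]{KLW} asked for a Khintchine theorem for fractal measures. Theorem \ref{main} gives one for all such products.

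\begin{theorem}[Khintchine and Groshev theorems for products]\label{khintchine}
Let $\lambda=\lambda_1\times\lambda_2$ be as in Theorem \ref{main}, and let $\psi:\N\to(0,\infty)$ be non-increasing.
\begin{enumerate}
\item The set of $v$ such that $\|qv-p\|_\infty<\psi(q)$ for infinitely many $(p,q)\in\Z^d\times\N$ has $\lambda$-measure $0$ if $\sum_n\psi(n)^d<\infty$, and $1$ otherwise.
\item The set of $v$ such that $|q\cdot v-p|<\psi(\|q\|_\infty)$ for infinitely many $(p,q)\in\Z\times(\Z^d\setminus\{0\})$ has $\lambda$-measure $0$ if $\sum_n n^{d-1}\psi(n)<\infty$, and $1$ otherwise.
\end{enumerate}
\end{theorem}

Thus a vector whose $d\ge2$ coordinates are drawn independently from arbitrary Ahlfors regular sets of positive dimension obeys the same zero-one laws as a Lebesgue typical vector. For instance, every point of $F_2$ is badly approximable, but almost no point of $F_2\times F_2$ is. The same holds for any two Ahlfors regular subsets of $F_2$ of positive dimension, however they are constructed.

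\begin{remark}
In the setting of \cite{Ubi} the space is itself a product, so the translate of a product measure splits, and the curvature condition there is designed to exclude such measures. Our theorem concerns a simple group and does not contain that of \cite{Ubi}. Nor does it contain \cite{BHZ2,Zha}, which allow self-similar measures that are not doubling. We do not treat products in which both factors live in dimension at least two and neither splits further. The exponent $c$ is not made explicit.
\end{remark}

The idea of the proof is the following. Without self-similarity, the next digits of $(x,y)$ may depend on the current position in $X$, and they can steer the orbit. This is how the counterexamples work. We therefore freeze $x$ and follow the measure on $X$ obtained by letting only $y$ vary. The next digits of $x$ are independent of a point chosen from this measure, so they act on it as a random projection.

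A projection inequality shows that the information of the measure at a small scale essentially never decreases. The digits of $y$ supply positive dimension along a $d$-dimensional abelian subalgebra $V\subset\g$. By Bourgain's projection theorem, the information then increases at a definite speed unless the dimension along $V$ is almost full. Since the information is bounded, at some time the dimension along $V$ is almost full. Now $\exp V$ is horospherical for a diagonal flow that commutes with the motion in $x$, and that flow spreads the measure in all directions. The spectral gap finishes the proof. No closing lemma is used.

The scheme of gaining dimension by projection theorems and concluding by a spectral gap comes from \cite{BFLM}. It was developed for $G/\Gamma$ in \cite{LMW,Yan,BH,BHZ1,BHZ2}. Proposition \ref{growth} is a form of the multislicing method of B\'enard and He \cite{BH}, and Lemma \ref{noloss} is a subcritical projection estimate in their sense. The use of a horospherical subgroup in Proposition \ref{spread} is in the spirit of \cite{Ven,LMW}, and a factorization of the diagonal flow like \eqref{factor} is used by Chow and Yang \cite{CYa}. What is new is the use of one coordinate as a permanent source of dimension while the others are conditioned on. This removes the need for a random walk.

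Throughout, $d\ge2$, $\lambda=\lambda_1\times\lambda_2$ and $z_0$ are fixed, and implicit constants may depend on them. We let $\alpha\in(0,1]$ be an exponent for both measures in Definition \ref{friendly}, and we put $D=\dim G$. The elementary matrices are $E_{i,j}$, the algebra $\g$ carries the Frobenius norm, and $g\cdot f(z)=f(gz)$.

\section{Mixing and non-divergence}

Define
\begin{align*}
 b_\tau&=\diag(e^{\tau/d},\ldots,e^{\tau/d},1,e^{-(d-1)\tau/d}),\\
 c_s&=e^{-s/(d+1)}\diag(1,\ldots,1,e^s,1).
\end{align*}
Then
\begin{equation}\label{factor}
 a_t=b_tc_{t/d},\qquad b_\tau c_s\,u(x,y)=u(e^\tau x,\,e^{(d-1)\tau/d+s}y)\,b_\tau c_s.
\end{equation}
Let $V=\langle E_{d,j}:j\ne d\rangle$. The map $\Ad(c_s)$ multiplies $V$ by $e^s$. For $s\ge0$ it preserves $V^\perp$ and does not expand it. So $\exp V$ is the expanding horospherical subgroup of $c_1$.

We write $\bb(\sigma)=\{Y\in\g:\|Y\|\le e^{-\sigma}\}$. A point $z\in X$ is \emph{$\sigma$-thick} if $Y\mapsto\exp(Y)z$ is injective on $\bb(\sigma)$.

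The next two facts are standard. For the first see \cite[Section 3]{KM99}. The second follows from \cite[Theorem 2.3]{KM12} and a partition of unity; see also \cite{KMi}.

\begin{lemma}[Mixing and translates of horospheres]\label{mixing}
There are $l\in\N$ and $\kappa_0,\kappa_1>0$, depending only on $d$, with the following properties.
\begin{enumerate}
\item For $g\in G$ and real smooth $f_1,f_2$,
\[
 \langle g\cdot f_1,f_2\rangle=\int f_1\,d\mu_G\int f_2\,d\mu_G+O(\|g\|^{-\kappa_0}\|f_1\|_{H^l}\|f_2\|_{H^l}).
\]
\item For $\chi\in C_c^\infty(V)$, $s\ge1$ and every $\kappa_1s$-thick $z$,
\[
 \int_Vf(c_s\exp(Y)z)\chi(Y)\,dY=\int_V\chi\int f\,d\mu_G+O_\chi(e^{-\kappa_1s}\|f\|_{S^l}).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Non-divergence]\label{nondiv}
There is $\kappa_2>0$ with the following property. If $g\in G$ is diagonal and its first $d$ diagonal entries are at least $1$, then for $\sigma\ge1$
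\[
 \lambda(\{v: gu(v)z_0\text{ is not $\sigma$-thick}\})\ll e^{-\kappa_2\sigma}.
\]
This applies to $g=b_\tau c_s$ whenever
\begin{equation}\label{range}
 t/2\le\tau\le t,\qquad 0\le s\le t/d.
\end{equation}
\end{lemma}
\begin{proof}
Write $z_0=g_0\Z^{d+1}$ and $h(v)=gu(v)g_0$. Cover $\supp\lambda$ by finitely many small balls $B$ centered in it. We use \cite[Theorem 4.3]{KLW}, which says the following for a doubling measure $\lambda$. Suppose that for every non-zero decomposable $w\in\bigwedge^j\Z^{d+1}$, $1\le j\le d$, the function $\|h(\cdot)w\|$ is $(C,\alpha)$-good for $\lambda$ on $3^dB$ and has supremum at least $\rho\in(0,1]$ on $B\cap\supp\lambda$. Then the set of $v\in B$ for which $h(v)\Z^{d+1}$ has a non-zero vector shorter than $\epsilon$ has measure $O((\epsilon/\rho)^\alpha)$. Here $F$ is called $(C,\alpha)$-good if, in each ball centered in $\supp\lambda$, the set where $|F|$ is less than $\epsilon$ times its supremum over the part of $\supp\lambda$ in that ball has relative measure at most $C\epsilon^\alpha$.

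The coordinates of $h(v)w$ are affine in $v$, and $\lambda$ is absolutely friendly. So goodness holds with uniform constants.

For the lower bound write $g_0w=w_1+w_2\wedge e_{d+1}$ with $w_1\in\bigwedge^j\R^d$ and $w_2\in\bigwedge^{j-1}\R^d$. The component of $u(v)g_0w$ in $\bigwedge^j\R^d$ is $w_1+w_2\wedge v$, and $g$ does not contract it. As $B\cap\supp\lambda$ lies in no hyperplane and $j-1<d$, this component vanishes on $B\cap\supp\lambda$ only if $w_1=w_2=0$. By compactness its supremum is $\gg\|g_0w\|\gg1$.

Finally, a lattice with no non-zero vector shorter than $\epsilon$ has injectivity radius $\gg\epsilon^{d+1}$ \cite[Proposition 3.5]{KM12}. The last assertion holds because $\tau/d\ge s/(d+1)$ in the range \eqref{range}.
\end{proof}

Given $\tau\ge0$, choose a maximal $e^{-\tau}$-separated set $\{x_Q\}$ in $\supp\lambda_1$. Partition $\supp\lambda_1$ into Borel sets $Q$ by assigning each point to a nearest $x_Q$. We call these sets \emph{$\tau$-cells}. For $x\in Q$ put $\xi=e^\tau(x-x_Q)$, so that $|\xi|\le1$. By the doubling property $\lambda_1(Q)\gg\lambda_1(B(x_Q,e^{-\tau}))$. Hence the law $\lambda_Q$ of $\xi$ conditioned on $x\in Q$ satisfies
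\begin{equation}\label{cell}
 \lambda_Q(\{\xi:\dist(\xi,\mathcal L)<\epsilon\})\ll\epsilon^\alpha
\end{equation}
for every affine hyperplane $\mathcal L\subset\R^{d-1}$, uniformly in $\tau$ and $Q$.

\begin{lemma}[Averages over a cell are small in $L^2$]\label{gap}
There is $\kappa_3>0$ such that, if $f$ is real with $\int f\,d\mu_G=0$ and $\ell\ge0$, then the function
\[
 F_Q(z)=\int f(b_\ell u(\xi,0)z)\,d\lambda_Q(\xi)
\]
satisfies $\|F_Q\|_{L^2(\mu_G)}\ll e^{-\kappa_3\ell}\|f\|_{S^l}$.
\end{lemma}
\begin{proof}
We have $\|F_Q\|_{L^2}^2=\iint\langle u(e^\ell(\xi-\xi'),0)\cdot f,f\rangle\,d\lambda_Q(\xi)\,d\lambda_Q(\xi')$. By \eqref{cell} the pairs with $|\xi-\xi'|<e^{-\ell/2}$ have measure $O(e^{-\alpha\ell/2})$. Apply Lemma \ref{mixing}(1) to the other pairs.
\end{proof}

\section{The information of a box}

For $B\subset\g$ and $z\in X$ we abbreviate $\exp(B)z$ to $Bz$. Thus $\Lambda Bz=\exp(\Lambda B)z$ for $\Lambda>0$.

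\begin{definition}[Box]
A \emph{$\sigma$-box} is a compact symmetric convex set $B$ with $\bb(3\sigma/2)\subset B\subset\bb(\sigma)$.
\end{definition}

Let $\sigma$ be large and $1\le\Lambda\le e^{\sigma/10}$. If $Y$ and $Y'$ have norm $O(\Lambda e^{-\sigma})$, then
\[
 \exp Y\exp Y'=\exp(Y+Y'+O(e^{-9\sigma/5})).
\]
The error lies in a tiny multiple of every $\sigma$-box, so boxes behave as in an abelian group. We use this without comment. Note also that $z'\in Bz$ if and only if $z\in Bz'$.

\begin{lemma}[Covering inequalities]\label{covering}
Let $\nu$ be a probability measure on $X$, let $\sigma$ be large, and let $1\le\Lambda\le e^{\sigma/10}$. Let $X'$ be the set of $\sigma/2$-thick points.
\begin{enumerate}
\item For every $\sigma$-box $B$ and every Borel set $E$,
\[
 \int_E\frac{\nu(\Lambda Bz)}{\nu(E\cap Bz)}\,d\nu(z)\ll\Lambda^D.
\]
\item If $B_1$, $B_2$ and $B_+=B_1+B_2$ are $\sigma$-boxes, and $B_\cap=B_1\cap B_2$, then
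\[
 \int_{X'}\frac{\nu(B_1z)\,\nu(B_2z)}{\nu(B_\cap z)\,\nu(4B_+z)}\,d\nu(z)\ll1.
\]
\item $\int_{X'}\nu(\bb(\sigma)z)^{-1}\,d\nu(z)\ll e^{D\sigma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $\Lambda B$ by $O(\Lambda^D)$ translates of $B/4$. This splits $\Lambda Bz'$ into $O(\Lambda^D)$ pieces, and each piece is contained in $Bz$ for each of its points $z$. So for any finite measure $\nu'$ and any $z'$,
\begin{equation}\label{basic}
 \int_{\Lambda Bz'}\frac{d\nu'(z)}{\nu'(Bz)}\ll\Lambda^D.
\end{equation}
For (1), take $\nu'=\nu|_E$ and integrate in $z'$ against $\nu$. For (3), take $\nu'=\nu$, $\Lambda=1$ and $B=\bb(\sigma)$, and integrate against $\mu_G$.

For (2), write the numerator as an integral over $z_1\in B_1z$ and $z_2\in B_2z$. Such points satisfy $z_2\in2B_+z_1\subset4B_+z$. Fix $z_1$ and $z_2$, and suppose that $z,z'\in X'$ are both related to them in this way. Then $z'=\exp(Y_1)z=\exp(Y_2)z$ with $Y_i\in3B_i$. Thickness gives $Y_1=Y_2$, so $z'\in3B_\cap z$. Integrating first in $z$ and using \eqref{basic}, we bound the integral in (2) by a constant times
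\[
 \iint\frac{1_{z_2\in2B_+z_1}}{\nu(2B_+z_1)}\,d\nu(z_2)\,d\nu(z_1)=1.\qedhere
\]
\end{proof}

From now until the end of Section \ref{sec_equid} we let $t\to\infty$. \emph{All times and scales, such as $\tau,s,\sigma,r,\ell$, are fixed multiples of $t$.} An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(e^{-ct})$ for some $c>0$. For random variables $A,A'$ we write $A\succeq A'$ if, for every fixed $\epsilon>0$, we have $A\ge A'-\epsilon t$ w.h.p. We write $A\approx A'$ if $A\succeq A'\succeq A$. Only boundedly many such relations will ever be combined. Two random boxes $B,B'$ are \emph{equivalent} if, for every fixed $\epsilon>0$, we have $e^{-\epsilon t}B\subset B'\subset e^{\epsilon t}B$ w.h.p.

Consider a random probability measure $\nu$ on $X$, some random boxes, and a random point $z$ whose law conditioned on these data is $\nu$. Suppose that $z$ is $\epsilon t$-thick w.h.p. for every $\epsilon>0$. The \emph{information} of a box is
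\[
 I(B)=-\log\nu(Bz).
\]
Lemma \ref{covering} and Markov's inequality give
\begin{gather}
 I(\Lambda B)\le I(B)\preceq I(\Lambda B)+D\log\Lambda,\label{R1}\\
 I(B_1)+I(B_2)\succeq I(B_1\cap B_2)+I(B_1+B_2),\label{R2}\\
 0\le I(\bb(\sigma))\preceq D\sigma.\label{R3}
\end{gather}
By \eqref{R1}, equivalent boxes satisfy $I(B)\approx I(B')$. In each application the boxes will lie between $\bb(1.2\sigma)$ and $\bb(0.95\sigma)$ for some $\sigma$. They are therefore $0.9\sigma$-boxes, as are their sums, their intersections and their dilates by $e^{\pm\epsilon t}$ for small $\epsilon$.

Our main example is the following. Let $(x,y)$ have law $\lambda$, and let $(\tau,s)$ satisfy \eqref{range}. Put
\[
 z_{\tau,s}(x,y)=b_\tau c_su(x,y)z_0,
\]
and let $\nu_{\tau,s,x}$ be the image of $\lambda_2$ under $y'\mapsto z_{\tau,s}(x,y')$. Since $x$ and $y$ are independent, this is the law of $z_{\tau,s}(x,y)$ given $x$. Thickness holds by Lemma \ref{nondiv}. So \eqref{R1}--\eqref{R3} apply to
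\[
 I_{\tau,s}(B)=-\log\nu_{\tau,s,x}\big(Bz_{\tau,s}(x,y)\big).
\]

\section{Projections at one scale}

The \emph{standard basis} of $\g$ consists of the $E_{i,j}$ with $i\ne j$ and a fixed basis of the diagonal matrices in $\g$. The map $\Ad(b_{dr})$ multiplies each basis vector by $e^{wr}$ for an integer $w\in[-d,d]$, its \emph{weight}. For $i<d$, the vectors $E_{i,d+1}$, $E_{d,d+1}$ and $E_{i,d}$ have weights $d$, $d-1$ and $1$. Their transposes have the opposite weights, and all other weights are $0$. Let $\g_{<p}$ be the span of the basis vectors of weight less than $p$. With $V^-=\langle E_{d,i}:i<d\rangle$ we have
\begin{equation}\label{Vflag}
 \g_{<p}\cap V=\begin{cases}0&\text{if }p\le-1,\\ V^-&\text{if }0\le p\le d-1,\\ V&\text{if }p=d.\end{cases}
\end{equation}

In this section we fix $(\tau,s)$ as in \eqref{range} and $0<r\le\sigma/100$, and we write $I=I_{\tau,s}$. For a subspace $W\subset\g$ put
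\[
 P(W)=\bb(\sigma+r)+(W\cap\bb(\sigma)),\qquad L(W)=I(P(W))-I(\bb(\sigma)).
\]
Thus $L(W)$ is the information of the projection along $W$ between the scales $e^{-\sigma}$ and $e^{-\sigma-r}$. By \eqref{R1} we have $0\preceq L(W)\preceq Dr$. The quantity
\[
 \Delta=L(0)-L(V)\ge0
\]
is the information \emph{along} $V$, and $\Delta/r$ plays the role of a local dimension along $V$. Sums over $p$ will always run over the $2d$ integers $-d<p\le d$. The aim of the section is the following estimate.

\begin{proposition}[Gain unless the dimension along $V$ is almost full]\label{layer}
For every $\eta\in(0,1)$ there is $\epsilon_0>0$, depending only on $\eta$, $d$ and $\alpha$, such that
\[
 \sum_pL(\g_{<p})\succeq dL(0)+\epsilon_0r\,1_{\Delta<(d-\eta)r}.
\]
\end{proposition}

We first isolate the randomness in $x$. Let $Q$ be the $\tau$-cell of $x$, and put $z_Q=z_{\tau,s}(x_Q,y)$ and $\nu_Q=\nu_{\tau,s,x_Q}$. By \eqref{factor} we have $z_{\tau,s}(x,y)=u(\xi,0)z_Q$. Given $Q$, the variables $\xi$ and $z_Q$ are \emph{independent}, with laws $\lambda_Q$ and $\nu_Q$.

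Define $L_Q$ as we defined $L$, with $(\nu_Q,z_Q)$ in place of $(\nu_{\tau,s,x},z_{\tau,s}(x,y))$. Since $|\xi|\le1$, the rules \eqref{R1}--\eqref{R3} apply to this pair too, and
\begin{equation}\label{transfer}
 L(W)\approx L_Q(W^\xi),\qquad W^\xi=\Ad(u(\xi,0))^{-1}W.
\end{equation}
Note that $V^\xi=V$. We put $n(\xi)=u(\xi,0)^{-1}e_{d+1}=(-\xi,0,1)$.

\begin{lemma}[No loss]\label{noloss}
For $W_0=0$ and for $W_0=V$ we have
\[
 \sum_pL(\g_{<p}+W_0)\succeq dL(W_0).
\]
\end{lemma}
\begin{proof}
Let $J=\{1,\ldots,d-1,d+1\}$. Let $H\simeq GL_d(\R)$ be the group of invertible matrices that fix $e_d$ and preserve $\langle e_j:j\in J\rangle$. It normalizes $V$. An element of $H$ that fixes $e_{d+1}$ is the product of a matrix commuting with $b_1$ and the exponential of a vector of weight $-d$. It therefore preserves every $\g_{<p}$.

Given $Q$, take independent samples $\xi_j$, $j\in J$, of $\lambda_Q$, independent also of $z_Q$. Define $M\in H$ by $Me_j=n(\xi_j)$. Then $|\det M|$ is the product of the distances from each $\xi_j$ after the first to the affine span of the earlier ones. By \eqref{cell}, for every $\epsilon>0$ we have $\|M\|+\|M^{-1}\|\le e^{\epsilon t}$ w.h.p.

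Let $\pi_j\in H$ be the permutation matrix that exchanges $e_j$ and $e_{d+1}$. The matrix $u(\xi_j,0)M\pi_j$ fixes $e_{d+1}$, so
\begin{equation}\label{apartment}
 \g_{<p}^{\xi_j}=\Ad(M)\Ad(\pi_j)\g_{<p}.
\end{equation}
The space $\Ad(\pi_j)\g_{<p}$ is spanned by the basis vectors $e$ with $w_j(e)<p$, where $w_j$ is the weight for $\pi_jb_{dr}\pi_j^{-1}$. The product of these $d$ diagonal matrices is the identity. Hence $\sum_jw_j(e)=0$ for every $e$.

Let $\mathcal S$ be the set of basis vectors not in $W_0$, ordered in any way. For $S\subset\mathcal S$, let $W_S$ be the span of all basis vectors of $\g$ not in $S$, and put $\varphi(S)=L_Q(\Ad(M)W_S)$. Then $\varphi(\emptyset)\approx0$ and $\varphi(\mathcal S)=L_Q(W_0)$. The box $P(\Ad(M)W_S)$ is equivalent to the image under $\Ad(M)$ of a coordinate box. So \eqref{R2} gives
\[
 \varphi(S)+\varphi(S')\succeq\varphi(S\cup S')+\varphi(S\cap S').
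\]
As in the proof of Shearer's inequality, apply this to $S_{\le e}$ and $\mathcal S_{<e}$ for each $e\in S$, and add. We get
\[
 \varphi(S)\succeq\sum_{e\in S}\big(\varphi(\mathcal S_{\le e})-\varphi(\mathcal S_{<e})\big).
\]
Sum this over the sets $S_{j,p}=\{e\in\mathcal S:w_j(e)\ge p\}$. Each $e$ lies in exactly $\sum_j(w_j(e)+d)=d^2$ of them, so $\sum_{j,p}\varphi(S_{j,p})\succeq d^2\varphi(\mathcal S)$. By \eqref{apartment} this says that
\[
 \sum_{j\in J}F(\xi_j)\succeq0,\qquad\text{where } F(\xi)=\sum_pL_Q(\g_{<p}^\xi+W_0)-dL_Q(W_0).
\]
Given $(Q,z_Q)$, the variables $F(\xi_j)$ are independent and identically distributed. By Jensen's inequality,
\[
 \Prob(F(\xi)<-\epsilon t)^d\le\Prob\Big(\sum_jF(\xi_j)<-d\epsilon t\Big).
\]
So $F(\xi)\succeq0$, and the lemma follows from \eqref{transfer}.
\end{proof}

Next we show that $\lambda_2$ provides positive dimension along $V$ at every scale. Put $\delta=e^{-r}$ and $P=P(V)$. For $\delta\le\rho\le1$ let $P_\rho=\bb(\sigma+r)+\rho(V\cap\bb(\sigma))$.

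\begin{lemma}[Non-concentration along $V$]\label{source}
If $z$ is $\sigma/2$-thick and $\delta\le\rho\le1$, then
\[
 \nu_Q(20P_\rho z)\ll\rho^\alpha\nu_Q(60Pz).
\]
\end{lemma}
\begin{proof}
Write $z(y)=z_{\tau,s}(x_Q,y)$ and $K=e^{(d-1)\tau/d+s}$. Then
\[
 z(y')=\exp(K(y'-y)E_{d,d+1})z(y),
\]
and $E_{d,d+1}\in V$. Put $R=e^{-\sigma}/K$ and $\mathcal Y=\{y\in\supp\lambda_2:z(y)\in20P_\rho z\}$.

Suppose that $y,y'\in\mathcal Y$ and $|y-y'|\le2R$. Thickness gives $K(y'-y)E_{d,d+1}\in60P_\rho$, and so $|y-y'|\le120\rho R$.

Choose a maximal set of points $y_i\in\mathcal Y$ with mutual distances greater than $2R$. The intervals of radius $120\rho R$ around them cover $\mathcal Y$. By Definition \ref{friendly},
\[
 \lambda_2(\mathcal Y)\ll\rho^\alpha\sum_i\lambda_2(B(y_i,R)).
\]
The intervals $B(y_i,R)$ are disjoint, and $z(\cdot)$ maps them into $60Pz$.
\end{proof}

Let $N_\delta(A)$ be the least number of balls of radius $\delta$ that cover $A$. We need Bourgain's projection theorem \cite{Bou}, in the form of He \cite[Theorem 1]{He} for projections of rank one. There the exponent of $N_\delta(A)$ is fixed up to a small error. Uniformity over a compact range of exponents follows by taking a finite cover.

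\begin{theorem}[Discretized projection theorem]\label{bourgain}
For every $\kappa>0$ there is $\epsilon_1>0$ such that the following holds for small $\delta$. Let $A\subset B(0,2)\subset\R^d$ satisfy $\delta^{-\kappa}\le N_\delta(A)\le\delta^{-d+\kappa}$, and let $n$ be a random unit vector. Suppose that
\[
 N_\delta(A\cap B(a,\rho))\le\delta^{-\epsilon_1}\rho^\kappa N_\delta(A),\qquad
 \Prob(|n\cdot w|\le\rho)\le\delta^{-\epsilon_1}\rho^\kappa
\]
for all $\rho\ge\delta$, all $a$ and all unit vectors $w$. Then, with probability at least $1-\delta^{\epsilon_1}$, every $A'\subset A$ with $N_\delta(A')\ge\delta^{\epsilon_1}N_\delta(A)$ satisfies
\[
 N_\delta(n\cdot A')\ge\delta^{-\epsilon_1}N_\delta(A)^{1/d}.
\]
\end{theorem}

\begin{lemma}[Gain inside $V$]\label{gain}
Put $\Delta'=L(V^-)-L(V)$. For every $\eta\in(0,1)$ there is $\epsilon_0=\epsilon_0(\eta,d,\alpha)>0$ such that w.h.p.
\[
 \Delta\ge(d-\eta)r\qquad\text{or}\qquad\Delta'\ge\Delta/d+\epsilon_0r.
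\]
\end{lemma}
\begin{proof}
Take $\epsilon_1$ from Theorem \ref{bourgain} with $\kappa=\min(\alpha,\eta)/4$. Put $\epsilon_0=\epsilon_1/4$, and let $\epsilon>0$ be small in terms of $\kappa$ and $\epsilon_1$. Fix a cell $Q$ and write $\nu=\nu_Q$. Identify $V$ with $\R^d$ through the entries of row $d$. Then $h_\xi=(V^-)^\xi$ is the hyperplane orthogonal to $(-\xi,1)$. By \eqref{cell}, its unit normal $n_\xi$ satisfies the hypothesis of Theorem \ref{bourgain}.

Define $\Delta_Q(z)$ and $\Delta'_Q(\xi,z)$ by
\[
 e^{-\Delta_Q}=\frac{\nu(\bb(\sigma+r)z)}{\nu(Pz)},\qquad e^{-\Delta'_Q}=\frac{\nu(P(h_\xi)z)}{\nu(Pz)}.
\]
Call $z\in\supp\nu$ \emph{regular} if it is $\sigma/2$-thick and $\nu(200Bz)\le\delta^{-\epsilon}\nu(Bz)$ both for $B=P$ and for $B=\bb(\sigma+r)$. The point $z_Q$ is regular w.h.p. Let $\mathcal E$ be the set of pairs $(\xi,z)$ with $z$ regular and
\[
 \Delta_Q<(d-\eta/2)r,\qquad\Delta_Q'<\Delta_Q/d+2\epsilon_0r.
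\]
By \eqref{transfer} it is enough to prove that $(\lambda_Q\times\nu)(\mathcal E)\le\delta^\epsilon$ for large $t$, uniformly in $Q$. Suppose that this fails.

We first localize. For a regular $z$ and $z_*\in Pz$ we have
\begin{equation}\label{mstar}
 \nu(60Pz)\le\nu(100Pz_*)\le\nu(200Pz)\le\delta^{-\epsilon}\nu(Pz).
\end{equation}
Hence, by Fubini,
\[
 \int\frac{(\lambda_Q\times\nu)(\{(\xi,z)\in\mathcal E:z\in Pz_*\})}{\nu(100Pz_*)}\,d\nu(z_*)\ge\delta^{2\epsilon}.
\]
Fix $z_*$ at which the integrand is at least $\delta^{2\epsilon}$, and put $m_*=\nu(100Pz_*)$. By the pigeonhole principle there is $\gamma\in[0,d-\eta/2]$ such that
\[
 \mathcal E_*=\{(\xi,z)\in\mathcal E:z\in Pz_*,\ \gamma r\le\Delta_Q\le(\gamma+\epsilon)r\}
\]
has measure at least $\delta^{3\epsilon}m_*$.

Now we pass to $\R^d$. As $z_*$ is close to a thick point, we can define $\phi:3Pz_*\to V$ by $\phi(\exp(Y)z_*)=e^\sigma Y_V$, where $Y_V$ is the orthogonal projection of $Y$ to $V$. Let $\varpi$ be the image under $\phi$ of $m_*^{-1}\nu|_{3Pz_*}$. It has mass at most $1$.

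Let $(\xi,z)\in\mathcal E_*$ and $\delta\le\rho\le1$. The box $3P$ has width $O(e^{-\sigma-r})$ in the directions of $V^\perp$. So the preimage of $B(\phi(z),10\rho)$ lies in $20P_\rho z$. In the other direction, $\phi$ maps $\bb(\sigma+r)z$ into $B(\phi(z),2\delta)$, and it maps $P(h_\xi)z$ into the $2\delta$-neighborhood $\Sigma_{\xi,z}$ of $\phi(z)+h_\xi$. Lemma \ref{source}, regularity and \eqref{mstar} now give
\begin{gather}
 \varpi(B(\phi(z),10\rho))\ll\rho^\alpha,\label{g1}\\
 \delta^{\gamma+2\epsilon}\le\varpi(B(\phi(z),2\delta))\le\delta^{\gamma-\epsilon},\label{g2}\\
 \varpi(\Sigma_{\xi,z})\ge\delta^{\gamma/d+2\epsilon_0+2\epsilon}.\label{g3}
\end{gather}

Let $A_\xi=\{\phi(z):(\xi,z)\in\mathcal E_*\}$ and $A=\bigcup_\xi A_\xi$. By \eqref{g1} and the lower bound in \eqref{g2},
\[
 N_\delta(A)\le\delta^{-\gamma-O(\epsilon)},\qquad N_\delta(A\cap B(a,\rho))\le\rho^\alpha\delta^{-\gamma-O(\epsilon)}\quad(\rho\ge\delta).
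\]
Taking $\rho=\delta$ we see that $\gamma\ge\alpha-O(\epsilon)$.

For $\xi$ in a set of $\lambda_Q$-measure at least $\delta^{4\epsilon}$, the fibre of $\mathcal E_*$ over $\xi$ has $\nu$-measure at least $\delta^{4\epsilon}m_*$. For these $\xi$, the upper bound in \eqref{g2} gives $N_\delta(A_\xi)\ge\delta^{-\gamma+O(\epsilon)}$. So Theorem \ref{bourgain} applies to $A$. Since $4\epsilon<\epsilon_1$, for one of these $\xi$ it gives
\[
 N_\delta(n_\xi\cdot A_\xi)\ge\delta^{-\gamma/d-\epsilon_1+O(\epsilon)}.
\]
On the other hand, \eqref{g3} gives $N_\delta(n_\xi\cdot A_\xi)\ll\delta^{-\gamma/d-2\epsilon_0-2\epsilon}$. As $2\epsilon_0=\epsilon_1/2$, this is a contradiction when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer}]
Lemma \ref{noloss} with $W_0=0$ gives the bound without the last term. For the gain, note that $\g_{<p}$ and $V$ are spanned by basis vectors. So \eqref{R2} gives
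\[
 L(\g_{<p})\succeq L(\g_{<p}+V)+\big(L(\g_{<p}\cap V)-L(V)\big).
\]
By \eqref{Vflag}, the last bracket equals $\Delta$ for $d-1$ values of $p$, equals $\Delta'$ for $d$ values, and vanishes for $p=d$. Summing and using Lemma \ref{noloss} with $W_0=V$, we get
\[
 \sum_pL(\g_{<p})\succeq dL(V)+(d-1)\Delta+d\Delta'=dL(0)+d\Delta'-\Delta.
\]
Now apply Lemma \ref{gain}.
\end{proof}

\section{Growth of the dimension}

Fix $\eta\in(0,1)$ and the corresponding $\epsilon_0$. Let $0<r\le\sigma/(100d)$ be such that $N=\sigma/(10r)$ is an integer. We write $P_q$, $L_q$ and $\Delta_q$ for the objects $P(\cdot)$, $L$ and $\Delta$ of the previous section, taken at the scale $\sigma+qr$ in place of $\sigma$. Put
\begin{align*}
 \Phi_{\tau,s}(\sigma)&=\frac1N\sum_{q=0}^{N-1}I_{\tau,s}(\bb(\sigma+qr)),\\
 \beta_{\tau,s}(\sigma)&=\frac1N\,\#\{0\le q<N:\Delta_q<(d-\eta)r\}.
\end{align*}

\begin{proposition}[One step of the flow]\label{growth}
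If $(\tau,s)$ and $(\tau+dr,s)$ satisfy \eqref{range}, then
\[
 \Phi_{\tau+dr,s}(\sigma)\succeq\Phi_{\tau,s}(\sigma)+\epsilon_0r\beta_{\tau,s}(\sigma)-C_dr^2/\sigma,
\]
where $C_d$ depends only on $d$.
\end{proposition}
\begin{proof}
Write $I=I_{\tau,s}$ and $\bb_q=\bb(\sigma+qr)$. Fix $q$ and let $R=\Ad(b_{dr})^{-1}\bb_q$. Then $I_{\tau+dr,s}(\bb_q)=I(R)$.

For $-d\le p\le d$ let $R_p=R+\bb_{q+p}$. This is equivalent to the coordinate box whose side along a vector of weight $w$ is $e^{-\sigma-(q+\min(w,p))r}$. In particular $R_d$ is equivalent to $R$, and $R_{-d}$ to $\bb_{q-d}$. Moreover $R_p+\bb_{q+p-1}$ is equivalent to $R_{p-1}$, and $R_p\cap\bb_{q+p-1}$ to $P_{q+p-1}(\g_{<p})$. So \eqref{R2} gives
\[
 I(R_p)-I(R_{p-1})\succeq L_{q+p-1}(\g_{<p}).
\]
Summing over $p$, we get
\[
 I_{\tau+dr,s}(\bb_q)\succeq I(\bb_q)-\sum_{i=1}^dL_{q-i}(0)+\sum_pL_{q+p-1}(\g_{<p}).
\]
Now average over $0\le q<N$. Replacing the indices $q-i$ and $q+p-1$ by $q$ changes only $O_d(1)$ terms of the total sum, and each such term satisfies $0\preceq L\preceq Dr$. This costs $O_d(r/N)$. The result then follows from Proposition \ref{layer}.
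\end{proof}

\begin{proposition}[From $V$ to $G$]\label{spread}
There is a rational $\theta_0\in(0,1/10)$, depending only on $d$, with the following property. Put $m=Nr=\sigma/10$ and $s_1=\sigma+m/2$. Suppose that $(\tau,s)$ and $(\tau,s+s_1)$ satisfy \eqref{range}, and let $0<\sigma'\le\theta_0m$. Then w.h.p.
\[
 \beta_{\tau,s}(\sigma)\le\eta\quad\Longrightarrow\quad I_{\tau,s+s_1}(\bb(\sigma'))\ge D\sigma'-(d+3)\eta m.
\]
\end{proposition}
\begin{proof}
Write $I=I_{\tau,s}$ and $\nu=\nu_{\tau,s,x}$. For $0\le q\le N$ let
\[
 T_q=(V\cap\bb(\sigma+qr))+(V^\perp\cap\bb(\sigma)).
\]
The intersection of $T_{q+1}$ and $P_q(V)$ is equivalent to $\bb(\sigma+(q+1)r)$, and their sum is equivalent to $T_q$. By \eqref{R2} we have $I(T_{q+1})-I(T_q)\succeq\Delta_q$. Hence
\[
 I(T_N)-I(\bb(\sigma))\succeq\sum_{q<N}\Delta_q.
\]
If $\beta_{\tau,s}(\sigma)\le\eta$, the last sum is at least $(1-\eta)(d-\eta)m$.

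Put $\eta'=(d+2)\eta$. Let $E$ be the set of $z\in X$ such that $z$ is $\sigma/2$-thick, $c_\sigma z$ is $\kappa_1m/2$-thick, and
\begin{equation}\label{Vfull}
 \nu(T_Nz)\le e^{-(d-\eta')m}\nu(\bb(\sigma)z).
\end{equation}
By the previous paragraph and Lemma \ref{nondiv}, w.h.p. the condition $\beta_{\tau,s}(\sigma)\le\eta$ implies $z_{\tau,s}(x,y)\in E$. We claim that for every $z'\in X$ the set $S=E\cap c_{s_1}^{-1}(\bb(\sigma')z')$ satisfies
\begin{equation}\label{claim}
 \nu(S)\ll e^{\eta'm-D\sigma'}.
\end{equation}

Fix $z_*\in S$. The points of $\bb(\sigma)z_*$ have the form $\exp(Z)\exp(Y)z_*$, with $Z\in V^\perp$ and $Y\in V$ of norm at most $2e^{-\sigma}$. Cut the range of $Z$ into $O(1)$ sets of diameter at most $e^{-\sigma}/2$, and cut $V$ into cubes of diameter $e^{-\sigma-m}/2$. This splits $\bb(\sigma)z_*$ into pieces. A piece that contains a point $z\in S$ lies in $T_Nz$. By \eqref{Vfull} its mass is at most $e^{-(d-\eta')m}\nu(3\bb(\sigma)z_*)$.

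Let us count these pieces. The map $\Ad(c_{s_1})$ does not expand $Z$, and it sends each cube to a set of diameter less than $e^{-m/2}$. So if a piece meets $S$, then $c_{s_1}\exp(Y)z_*\in3\bb(\sigma')z'$ for all $Y$ in its cube. After rescaling $Y$ by $e^\sigma$, the number of such pieces is
\[
 \ll e^{dm}\,\big|\{Y\in V:\|Y\|\le3,\ c_{m/2}\exp(Y)c_\sigma z_*\in3\bb(\sigma')z'\}\big|.
\]
By convolution, we can majorize the indicator function of $3\bb(\sigma')z'$ by a function $f\ge0$ with $\int f\,d\mu_G\ll e^{-D\sigma'}$ and $\|f\|_{S^l}\ll e^{l\sigma'}$. By Lemma \ref{mixing}(2), the Lebesgue measure above is $\ll e^{-D\sigma'}+e^{l\sigma'-\kappa_1m/2}$. This is $O(e^{-D\sigma'})$ if we take $\theta_0\le\kappa_1/(2D+2l)$. We have shown that
\[
 \nu(S\cap\bb(\sigma)z_*)\ll e^{\eta'm-D\sigma'}\nu(3\bb(\sigma)z_*)\qquad\text{for all }z_*\in S.
\]
Divide by the left side and integrate over $z_*\in S$. Lemma \ref{covering}(1) then gives \eqref{claim}.

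Finally, $\nu'=\nu_{\tau,s+s_1,x}$ is the image of $\nu$ under $c_{s_1}$. Put $E'=c_{s_1}E$ and $z'=z_{\tau,s+s_1}(x,y)$. By Lemma \ref{covering}(1) and Markov's inequality, w.h.p. the condition $z'\in E'$ implies
\[
 \nu'(\bb(\sigma')z')\le e^{\eta m/2}\,\nu'(E'\cap\bb(\sigma')z').
\]
Together with \eqref{claim} this proves the proposition.
\end{proof}

\begin{proposition}[Almost full dimension]\label{full}
Let $0<\omega<1/4$. There are a fixed multiple $\ell$ of $t$ with $0<\ell\le\omega t$, and boundedly many scales $\sigma'\in[2\ell,3\ell]$, such that w.h.p. at least one of these scales satisfies
\[
 I_{t-\ell,\,t/d}(\bb(\sigma'))\ge D\sigma'-\omega\ell.
\]
\end{proposition}
\begin{proof}
We choose the parameters in the following order. First put $\eta=\omega\theta_0/(9(d+3))$, which determines $\epsilon_0$. Next let $\sigma/t$ be a small rational number, and put
\[
 m=\sigma/10,\qquad\ell=\theta_0m/3,\qquad s_1=\sigma+m/2,\qquad s=t/d-s_1.
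\]
Then $(d+3)\eta m=\omega\ell/3$. We take $\sigma/t$ so small that $\ell\le\omega t$, $s\ge0$ and $8dD\sigma/t\le\epsilon_0\eta/4$.

Last, choose $r/t$ such that $\sigma/(10r)$, $2\ell/(10r)$ and $k=t/(4dr)$ are integers. We take it so small that $r\le\ell/(100d)$ and
\begin{equation}\label{rsmall}
 C_dr/\sigma\le\epsilon_0\eta/4,\qquad C_dkr^2/(2\ell)\le\omega\ell/3.
\end{equation}
This is possible because $kr=t/(4d)$ does not depend on $r$. Put $\tau_j=3t/4-\ell+jdr$ for $0\le j\le k$, so that $\tau_k=t-\ell$.

Add the inequalities of Proposition \ref{growth} at the times $(\tau_j,s)$, $j<k$. Since $0\le\Phi_{\tau,s}(\sigma)\preceq2D\sigma$ by \eqref{R3}, we get
\[
 \epsilon_0r\sum_{j<k}\beta_{\tau_j,s}(\sigma)\preceq2D\sigma+C_dkr^2/\sigma\le\epsilon_0\eta kr/2.
\]
So w.h.p. there is some $j<k$, depending on $(x,y)$, with $\beta_{\tau_j,s}(\sigma)\le\eta$.

Consider the scales $\sigma'=2\ell+qr$ that occur in $\Phi(2\ell)$, and let $\bar\sigma$ be their mean. They lie in $[2\ell,3\ell]$, and $3\ell=\theta_0m$. The implication in Proposition \ref{spread} holds w.h.p. for all $j$ and all these scales at once. So w.h.p. there is $j<k$ with
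\[
 \Phi_{\tau_j,t/d}(2\ell)\ge D\bar\sigma-\omega\ell/3.
\]
Now apply Proposition \ref{growth} with $2\ell$ in place of $\sigma$ and $t/d$ in place of $s$, and discard the gain. By \eqref{rsmall}, for every $j$ we have
\[
 \Phi_{\tau_k,t/d}(2\ell)\succeq\Phi_{\tau_j,t/d}(2\ell)-\omega\ell/3.
\]
Therefore $\Phi_{t-\ell,t/d}(2\ell)\ge D\bar\sigma-\omega\ell$ w.h.p., and one of the terms in this average satisfies the required bound.
\end{proof}

\section{Equidistribution}\label{sec_equid}

We prove a version of Theorem \ref{main} with a weight, which we shall need for the Diophantine application.

\begin{theorem}[Main result with a weight]\label{weighted}
For every $\theta\in(0,1]$ there is $c>0$ with the following property. Let $t\ge0$, and let $\varphi$ be a Borel function on $\R^d$ with
\[
 |\varphi|\le1,\qquad|\varphi(x,y)-\varphi(x',y)|\le e^{(1-\theta)t}|x-x'|.
\]
If $\int f\,d\mu_G=0$, then
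\[
 \int\varphi(v)f(a_tu(v)z_0)\,d\lambda(v)\ll_\theta e^{-ct}\|f\|_{S^l}.
\]
\end{theorem}
\begin{proof}
We may assume that $t$ is large, that $f$ is real and that $\|f\|_{S^l}=1$. Take $\ell$ from Proposition \ref{full} with $\omega=\min(\theta,\kappa_3)/5$. We use the notation $Q,x_Q,z_Q,\nu_Q$ for $\tau=t-\ell$ and $s=t/d$. By \eqref{factor},
\[
 a_tu(x,y)z_0=b_\ell u(\xi,0)z_Q.
\]
Replacing $\varphi(x,y)$ by $\varphi(x_Q,y)$ costs $O(e^{-\theta t+\ell})$, which is acceptable. Integrating first in $\xi$, we see that it is enough to bound
\[
 \sum_Q\lambda_1(Q)\int|F_Q|\,d\nu_Q,
\]
where $F_Q$ is the function in Lemma \ref{gap}.

For each scale $\sigma'$ in Proposition \ref{full}, let $E_{Q,\sigma'}$ be the set of $\sigma'$-thick points $z$ with $\nu_Q(\bb(\sigma')z)\le e^{-D\sigma'+2\omega\ell}$. Translation by $u(\xi,0)$ changes a box into an equivalent one. So Proposition \ref{full} shows that w.h.p. $z_Q$ lies in one of these sets. As $|F_Q|\le1$, it remains to bound the integral over a single set $E=E_{Q,\sigma'}$.

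The function $F_Q$ has Lipschitz constant $O(e^\ell)$, and $\sigma'\ge2\ell$. With $B=\bb(\sigma')/3$ we therefore have, for $z\in E$,
\[
 |F_Q(z)|\ll e^{D\sigma'}\int_{Bz}|F_Q|\,d\mu_G+e^{-\ell}.
\]
If $Bz'$ contains a point $z\in E$, then $Bz'\subset\bb(\sigma')z$. So $\nu_Q(E\cap Bz')\le e^{-D\sigma'+2\omega\ell}$ for every $z'\in X$. Fubini and Lemma \ref{gap} give
\[
 \int_E|F_Q|\,d\nu_Q\ll e^{2\omega\ell}\|F_Q\|_{L^1(\mu_G)}+e^{-\ell}\ll e^{-\kappa_3\ell/2}+e^{-\ell}.
\]
Since $\ell$ is a fixed positive multiple of $t$, the theorem follows.
\end{proof}

Theorem \ref{main} is the case $\theta=1$, applied to $f-\int f\,d\mu_G$. We take for $\varphi$ the function of $y$ alone, of modulus one, that turns the inner integral into its absolute value.

\section{Diophantine consequences}

The deduction of Theorem \ref{khintchine} follows the lines of \cite{KM99,KL,BHZ1}. We take $z_0=\Z^{d+1}$.

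Let $X(\epsilon)$ be the set of lattices with a non-zero vector of sup norm less than $\epsilon$. For bounded $\epsilon$ we have $\mu_G(X(\epsilon))\asymp\epsilon^{d+1}$ \cite[Proposition 7.1]{KM99}. Convolving the indicator function of $X(\epsilon)$ with a fixed bump function on $G$, we get a function $f_\epsilon$ with
\[
 1_{X(\epsilon/2)}\le f_\epsilon\le1_{X(2\epsilon)},\qquad\|f_\epsilon\|_{S^l}\ll1,\qquad\|f_\epsilon\|_{H^l}^2\ll\epsilon^{d+1}.
\]

\begin{proof}[Proof of Theorem \ref{khintchine}]
We begin with (1). For $n\ge1$ define $t_n$, $\epsilon_n$ and $z_n(v)$ by
\[
 e^{t_n}=2^n/\psi(2^n),\qquad\epsilon_n^{d+1}=2^n\psi(2^n)^d,\qquad z_n(v)=a_{t_n}u(v)z_0.
\]
Then $t_{n+1}-t_n\ge\log2$. The series $\sum\epsilon_n^{d+1}$ and $\sum\psi(n)^d$ converge or diverge together. For $K>0$, we have $z_n(v)\in X(K\epsilon_n)$ if and only if there is a non-zero $(p,q)\in\Z^d\times\Z$ with
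\begin{equation}\label{dani}
 \|qv-p\|_\infty<K\psi(2^n),\qquad|q|<K2^n.
\end{equation}

Suppose that the series converges. If $\|qv-p\|_\infty<\psi(q)$ has infinitely many solutions, then $z_n(v)\in X(2\epsilon_n)$ for infinitely many $n$. By Theorem \ref{main} applied to $f_{4\epsilon_n}$, the $n$th of these events has measure $O(\epsilon_n^{d+1}+e^{-ct_n})$. The Borel--Cantelli lemma finishes this case.

Suppose now that the series diverges. Replacing $\psi(q)$ by $\min(\psi(q),q^{-1/d})$ replaces $\epsilon_n$ by $\min(\epsilon_n,1)$, which preserves divergence. So we may assume that $\psi(q)\le q^{-1/d}$. Put
\[
 \pi_n=\int f_{\epsilon_n/2}\,d\mu_G\asymp\epsilon_n^{d+1},\qquad h_n=f_{\epsilon_n/2}-\pi_n,
\]
and for $k\le n$ let
\[
 C_{k,n}=\int h_k(z_k(v))\,h_n(z_n(v))\,d\lambda(v).
\]
With $c$ as in Theorem \ref{main}, fix $\theta\in(0,1)$ such that $l\theta<c(1-\theta)$.

If $t_k\le(1-\theta)t_n$, then $h_k(z_k(v))$ has Lipschitz constant $O(e^{(1-\theta)t_n})$ in $v$. Theorem \ref{weighted} gives $C_{k,n}\ll e^{-c't_n}$ for some $c'>0$.

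If $t_k>(1-\theta)t_n$, we apply Theorem \ref{main} at time $t_k$ to the function $h_k\,(a_{t_n-t_k}\cdot h_n)$. Its $S^l$ norm is $O(e^{l\theta t_n})$, and its integral is bounded by Lemma \ref{mixing}(1).

In both cases, after decreasing $c'$, we obtain
\[
 C_{k,n}\ll2^{-c'(n-k)}\sqrt{\pi_k\pi_n}+e^{-c't_n}.
\]
Summing over $k$ and $n$ gives
\[
 \int\Big|\sum_{n\le M}h_n(z_n(v))\Big|^2d\lambda(v)\ll1+\sum_{n\le M}\pi_n.
\]
Since $\sum\pi_n=\infty$, Chebyshev's inequality shows that $\sum_nf_{\epsilon_n/2}(z_n(v))=\infty$ for $\lambda$-almost every $v$. For such $v$, \eqref{dani} has a solution with $K=1$ for infinitely many $n$. Here $q\ne0$ because $\psi(2^n)<1$. So we may take $q>0$, and then $\|qv-p\|_\infty<\psi(2^n)\le\psi(q)$. As $\psi(2^n)\to0$, these solutions are infinite in number unless $v$ is rational. In that case there are infinitely many solutions anyway.

For (2), note that the lattice dual to $z_n(v)$ consists of the vectors
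\[
 \big(e^{-t_n/(d+1)}q,\ e^{dt_n/(d+1)}(p-q\cdot v)\big),\qquad(p,q)\in\Z\times\Z^d.
\]
Duality preserves $\mu_G$ and changes the Sobolev norms by bounded factors. So we can repeat the argument with $f_\epsilon$ composed with duality. We keep the same $t_n$, put $\epsilon_n^{d+1}=2^{nd}\psi(2^n)$, and in the divergent case truncate $\psi$ at $q^{-d}$.
\end{proof}

\end{document}
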